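\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\pf}{\noindent{\em Proof: }}

\begin{document}

\title{Pseudo-Anosov models and unknots in inviscid flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth nonsingular steady Euler flow on $S^3$, or on a
reducible closed oriented three-manifold, has a closed flowline which is
unknotted or is the core of a lens space summand. The only exceptions are
suspension flows on $S^1\times S^2$. On $S^3$, every unknotted flowline with
nonzero rotation number belongs to a Hopf link or to a two-component unlink of
flowlines. For Beltrami fields on $S^3$ we find an unknot whose circulation
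obeys a sharp upper bound. The proofs use Nielsen--Thurston theory in place of
holomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

Which knots must appear among the flowlines of a steady ideal fluid? Etnyre and
Ghrist \cite{EG} showed that on a Riemannian three-sphere the unknot is
unavoidable, provided the flow is nonsingular and real-analytic. Analyticity
divides their problem in two. Either the flow has a stratified integral, or it
is a Reeb flow and the theorem of Hofer, Wysocki and Zehnder \cite{HWZ} applies.

Later work has gone in two directions. The existence of a closed orbit, with no
control on its knot type or homotopy class, is now known on all closed oriented
three-manifolds other than torus bundles. See \cite{HT,Rec} for stable
Hamiltonian structures, \cite{CV2} for analytic Euler flows, and the recent
preprint \cite{WE} for smooth ones. For Reeb flows there is finer information.
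Hofer \cite{Hof} found contractible orbits on reducible manifolds, Cioba and
Wendl \cite{CW} obtained unknottedness in that setting, and Hryniewicz and
Salom\~ao \cite{HS} determined which unknotted orbits of a nondegenerate flow on
the tight $S^3$ bound disc-like cross-sections.

The latter results rest on contact geometry, whereas a smooth Euler flow need
not even be stable Hamiltonian \cite{CV2}. We give a topological argument which
applies to all smooth nonsingular steady solutions.

\subsection{The Euler equations}

Throughout, $M$ is a closed connected oriented three-manifold with a metric $g$
and a volume form $\mu$, and all data are $C^\infty$. An {\sc Euler field} is a
nowhere vanishing vector field $u$ such that, with $\alpha=\iota_ug$,
\begin{equation}
 \iota_ud\alpha=-dB\quad;\quad{\mathcal L}_u\mu=0
\end{equation}
for some function $B$. It is a {\sc Beltrami field} if $B$ is constant.

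A {\sc cross-section} is a compact transverse surface meeting every orbit. By
Schwartzman's theorem \cite{Sch,Fri}, a flow on a compact manifold, tangent to
the boundary, has one if and only if no invariant probability measure is
null-homologous. By the {\sc exterior} of a link of closed orbits we mean the
compact manifold obtained by blowing up each component to its normal circle
bundle. The flow extends smoothly to it.

\subsection{Statement of results}

A knot is a {\sc rational unknot} if its exterior has a compressing disc with
non-meridional boundary. Equivalently, it bounds an embedded disc or is a
Heegaard core of a lens space summand. We do not count $S^1\times S^2$ as a lens
space.

\begin{theorem}\label{thm_Main}
Let $u$ be an Euler field on $M$, where $M$ is $S^3$ or is reducible. Then some
closed flowline of $u$ is a rational unknot, unless $M=S^1\times S^2$ and $u$
has a cross-section. If $M$ has no lens space summand, this flowline bounds an
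embedded disc.
\end{theorem}

The product flow on $S^1\times S^2$ shows that the exception is needed. By
lifting to $S^3$ when $\pi_1M$ is finite, we see that, with the same exception,
every Euler field on a non-aspherical $M$ has a closed flowline of finite order
in $\pi_1M$.

On $S^3$ one unknot leads to another. The {\sc rotation number} of a closed
orbit in $S^3$ is the mean number of turns per period made about it by the
linearized flow, measured in the Seifert framing.

\begin{theorem}\label{thm_Pair}
Let $\gamma$ be an unknotted closed flowline of an Euler field on $S^3$, with
nonzero rotation number. Then exactly one of the following holds:
\begin{enumerate}
\item a meridian disc of the exterior of $\gamma$ is a cross-section, and
$\gamma$ forms a Hopf link with another closed flowline;
\item $\gamma$ forms a two-component unlink with another closed flowline.
\end{enumerate}
\end{theorem}

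Thus an Euler field on $S^3$ has at least two unknotted flowlines, unless it has
exactly one and that one has rotation number zero. We do not know whether this
last case occurs. The irrational linear flows show that two cannot be improved.
A sharp quantitative form of Theorem~\ref{thm_Main} for Beltrami fields is given
in \S\ref{sec_Short}.

In \S\ref{sec_Stable} we approximate the flow by flows which fibre over the
circle off a link of closed orbits, with uniform bounds. The use of linking with
equidistributed orbits to produce such fibrations comes from Colin, Dehornoy,
Hryniewicz and Rechtman \cite{CDHR}. In \S\ref{sec_NT} we make the monodromy
pseudo-Anosov. (Zung \cite{Zun} relates stable Hamiltonian and pseudo-Anosov
flows in another way.) The main step, in \S\ref{sec_Spheres}, finds a curve on a
sphere which is essential in a leaf of the stable foliation. This gives an unknot
of bounded period, and we pass to the limit in \S\ref{sec_Proof}.

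\section{Stable and fibred structures for steady Euler flows}\label{sec_Stable}

\subsection{Rational unknots}

Here $Y$ is a compact oriented three-manifold.

\begin{lemma}\label{lem_Sat}
If a tubular neighborhood of a knot $o\subset Y$ contains a knot $c$ of nonzero
winding number which bounds an embedded disc in $Y$, then $o$ is a rational
unknot.
\end{lemma}
\pf
Let $T$ bound the neighborhood. By innermost disc exchanges, we may assume that
the disc meets $T$ only in circles essential on $T$. There is such a circle,
since $c$ is not contractible in the neighborhood. One which is innermost on the
disc bounds a compressing disc for $T$ missing $c$. This lies outside, because
every meridian disc meets $c$. Its boundary is not a meridian, for otherwise
some sphere would have nonzero intersection number with $c$.
\qed

\begin{lemma}\label{lem_Slope}
Let $T\subset Y$ be a torus, and let $s$ be a real slope on $T$ which is not the
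slope of a compressing disc. Then no simple closed curve on $T$ whose slope is
sufficiently near $s$, and different from $s$, is a rational unknot.
\end{lemma}
\pf
Each side of $T$ has at most one compressing slope, and such a curve $o$ has
intersection number at least two with each of these. The exterior of $o$ in
$T\times[-1,1]$ is a pair of pants times a circle. Attach a 2-handle along a
compressing disc on each side which has one. The result is a Seifert manifold
with incompressible boundary, from which some balls have been removed, since
each handle contributes a fibre of multiplicity at least two. The rest of $Y$ is
attached along spheres and incompressible tori. So the torus around $o$ is
incompressible in the exterior of $o$.
\qed

\subsection{Weak stability}

Call a nonsingular $\mu$-preserving field $X$ {\sc weakly stable} if there is a
continuous 1-form $\beta$ such that, in the sense of distributions,
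\begin{equation}
 \beta(X)>0\quad;\quad d\beta=h\,\iota_X\mu,\quad h\in L^\infty .
\end{equation}
The function $h$ is then invariant under the flow.

By Arnold's theorem \cite{AK}, each component of the preimage under $B$ of a
compact interval of regular values is a {\sc layer}. This means that it has
coordinates $(\theta,r)\in T^2\times[0,1]$ in which $u=v(r)\cdot\del_\theta$ and
the density of $\mu$ depends only on $r$. The next result adapts the
interpolation of stabilizing forms in \cite{CV1,CV2}.

\begin{prop}\label{prop_Stab}
Given an Euler field $u$ and finitely many level sets of $B$, there are finitely
many disjoint layers, missing these level sets, with the following property.
Suppose that $X=u$ off a compact subset of the interiors of the layers, and that
on each layer $X$ is a nonvanishing field $v(r)\cdot\del_\theta$ of nonconstant
direction. Then $X$ is weakly stable.
\end{prop}
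\pf
Let $R$ be the set of regular values of $B$ other than the given ones. Let
$\mathcal Z$ be the space of smooth closed 2-forms with compact support in
$B^{-1}(R)$. On $C=\{dB=0\}$ we have $d\alpha=f\iota_u\mu$ with $f$ bounded. By
Sard's theorem, $C\cup B^{-1}(R)$ has full measure.

Since $dB\wedge d\alpha=0$, we have $\chi(B)d\alpha\in\mathcal Z$ for
$\chi\in C_c^\infty(R)$. As $\chi$ increases to $1$ on $R$, the form
\[
 \rho=d\alpha-1_C\,d\alpha-\chi(B)d\alpha
\]
tends to zero in $L^4$. Each $\rho$ is an $L^4$ limit of elements of
$\mathcal Z$, so it is closed and its class lies in the image of $\mathcal Z$ in
$H^2(M;\real)$. This image is finite-dimensional, so there are
$\rho'\in\mathcal Z$ tending to zero with $\rho-\rho'$ exact. Its Hodge
primitive $\zeta$ tends to zero in $W^{1,4}\subset C^0$. Fix $\chi$ so that
$\beta=\alpha-\zeta$ is positive on $u$. Then $\beta$ is smooth on $B^{-1}(R)$,
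and $d\beta-1_Cf\iota_u\mu$ belongs to $\mathcal Z$. Choose the layers to contain
the support of this last form in their interiors.

It remains to redefine $\beta$ inside each layer. Near either end,
$\beta=p\cdot d\theta+dG$ with $p$ constant, and $p\cdot v>0$ by averaging over
the tori. Cutting off $G$ by a function of $r$ keeps the form closed and positive
on $X$. So we need only join the two constants by a path $p(r)$ with
$p\cdot v>0$ and $p'\cdot v=0$.

Let $e=v/|v|$ have angle $\psi(r)$, and write $p=ae+be^\perp$. The conditions
become $a>0$ and $a'=b\psi'$. Near each end, cut $b$ off to zero on an interval
so short that $a$ stays positive. On an interval where $\psi'\ne0$, interpolate
between the two resulting values of $a$, and put $b=a'/\psi'$.
\qed

\subsection{Fibred approximations}

In this subsection $C$ denotes constants independent of $\delta$.

\begin{prop}\label{prop_Approx}
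Let $X$ be weakly stable and let $0<a<\min\beta(X)$. For each small $\delta>0$
there are a smooth $\mu$-preserving field $X_\delta$, an integer
$N\geq1/\delta$, disjoint links $L^1,L^2$ of closed orbits of $X_\delta$, and
smooth closed 1-forms $\eta^i$ with rational periods on the exterior of $L^i$,
such that:
\begin{enumerate}
\item $X_\delta\to X$ uniformly as $\delta\to0$, and $L^i$ is a union of at most
$CN$ arcs, each $C^\infty$-close to an $X$-orbit segment of duration at most $C$;
\item $\eta^i$ has period $\pm1/N$ on each meridian of $L^i$;
\item $\eta^i(X_\delta)\geq a$.
\end{enumerate}
We may also arrange either of the following, with $L^0$ disjoint from
$L^1\cup L^2$.
\begin{enumerate}\setcounter{enumi}{3}
\item If $X$ has a null-homologous invariant probability measure, then
$X_\delta$ has a nonempty link $L^0$ of closed orbits which is zero in
$H_1(M;\real)$.
\item Suppose that $M=S^3$, that $\gamma$ is a closed orbit of $X$ with exterior
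$V$, and that some invariant probability measure on $M-\gamma$ has nonpositive
mean linking with $\gamma$. Then $X_\delta=X$ near $\gamma$, the convergence
$X_\delta\to X$ is uniform on $V$, and $X_\delta$ has a closed orbit $L^0$ with
nonpositive linking with $\gamma$.
\end{enumerate}
\end{prop}
\pf
{\em Chains.}
Choose disjoint flow boxes $Q_j=D_j\times[0,z_0]$ in which $X=\del_z$ and
$\mu=dx\,dy\,dz$, together with smaller closed discs in the $D_j\times\{0\}$
whose interiors meet every orbit. Let $D$ be the union of the smaller discs. A
{\sc step} is an orbit segment from $D$ to its first return. Partition $D$ into
finitely many cells of diameter less than $\delta$. A {\sc chain} is a cyclic
sequence of steps, each ending in the cell where the next begins.

Partition the steps into finitely many Borel classes, such that steps in one
class are $\delta$-close and have the same initial and final cells. The cells and
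classes are the vertices and edges of a directed graph which maps to $M$. The
flux of an invariant measure gives a nonnegative 1-cycle on this graph, in the
homology class of the measure.

The measures $h_+\mu$ and $h_-\mu$ are homologous, since $h\iota_X\mu$ is exact.
Being a pair of homologous cycles is a rational linear condition. We may
therefore change the edge weights by factors within $1\pm\delta$ so that they
become multiples of $1/N$ and the two cycles stay homologous. Choosing $Nw$ steps
from each class of weight $w$, we get two families $L_\pm$ of chains. Let $L^1$
and $L^2$ be two copies of $L_+\cup L_-$. The same argument gives $L^0$ in (4).

For (5), use instead countably many cells in $D-\gamma$, each of diameter less
than $\delta$ times its distance from $\gamma$. By Poincar\'e recurrence, a
nonnegative 1-cycle of finite mass on a countable graph is a convergent sum of
multiples of closed paths. As $H_1(S^3)=0$, we may simply truncate these sums to
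get $L_\pm$. For the measure in (5), one of the closed paths has nonpositive
linking with $\gamma$, and we take it for $L^0$.

{\em Closing the chains.}
Perturb the chosen steps so that they are disjoint. Then rotate the coordinates
$(x,y)$ so that the strands entering $Q_j$ have distinct $y$-coordinates and the
strands leaving it have distinct $x$-coordinates. In (5) we count the arcs of
$\gamma$ among the strands.

Fix a compactly supported area-preserving isotopy of $\real^2$ which carries
$(0,0)$ along the axis to $(1,0)$. Affine copies of it, supported in disjoint
thin horizontal strips, correct the $x$-coordinate at every jump. Copies in
disjoint thin vertical strips then correct the $y$-coordinate. Suspend these two
phases in the middle third of $Q_j$. This defines $X_\delta$, turns the chains
into closed orbits, and gives (1), (4) and (5).

In $Q_j$, the net angle through which an orbit arc of $X_\delta$ turns about a
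strand is bounded by a universal constant. Indeed, during either phase, two
points which are not in a common strip keep their order in one coordinate. Two
points in a common strip move by an affine copy of one fixed isotopy, and a
linear change of coordinates alters the absolute value of a net angle by at most
$\pi$. A straight segment also turns through a bounded angle about a strand,
because in each phase one coordinate of their difference is affine.

{\em The forms.}
Fix $i$. The exact currents $(L_+-L_-)/N-h\iota_X\mu$ have bounded mass and tend
weakly to zero. Their Hodge primitives $\xi$ therefore tend to zero in the space
of integrable forms. The form $\beta+\xi$ is closed off $L^i$ and satisfies (2).
After adding a small harmonic form to $\xi$, it has rational periods. Let $\eta$
be a smooth form on the exterior of $L^i$ in the same class.

Fix a small $\tau>0$, and let $\delta\ll\rho\ll\tau$. Take any $X_\delta$-orbit
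segment $\sigma$ off $L^i$, of duration $T=n\tau$, with division points
$p_0,\dots,p_n$. Choose $p_l'$ independently and uniformly in the $\rho$-ball
about $p_l$. Join these points by a polygon $\sigma'$ which is straight in fixed
flow boxes of $X$, using $Q_j$ for every piece which comes near the corrections.

Corresponding pieces of $\sigma$ and $\sigma'$, with the segments $p_lp_l'$,
form a quadrilateral. It links each strand a bounded number of times, and links
only strands passing within $C\rho$ of it. Since $h$ is bounded, there are at most
$C\rho^2N$ of these. Writing $\mathbb E$ for expectation, we obtain
\[
 \int_\sigma\eta\ \geq\ \mathbb E\int_{\sigma'}(\beta+\xi)-C\rho^2T-C_{\delta,\rho}.
\]
The last constant accounts for the two ends and does not depend on $\sigma$.

The polygon is nearly tangent to $X$, so
$\int_{\sigma'}\beta\geq(\min\beta(X)-o(1))T$ as $\rho\to0$. Also
$\mathbb E|\int_{\sigma'}\xi|\leq C_\rho T\int_M|\xi|$. Choose $\rho$ small, and
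then $\delta$. We get $\int_\sigma\eta\geq a'T-C_{\delta,\rho}$ for some $a'>a$.
By continuity this holds on the whole exterior. The average of $\eta$ under the
flow over a long time is the required $\eta^i$.
\qed

\section{Knotted orbits in pseudo-Anosov classes}\label{sec_NT}

We refer to \cite{FLP} for pseudo-Anosov maps. On each boundary torus of the
mapping torus of such a map, the suspended prongs trace parallel simple closed
curves, called {\sc degeneracy curves}. We orient them by the suspension flow.
The persistence of strong Nielsen classes says the following.

\begin{theorem}[Asimov--Franks \cite{AF}, Hall \cite{Hal}, Boyland \cite{Boy}]
\label{thm_Persist}
Let $f$ be an orientation-preserving homeomorphism of a compact oriented
surface, isotopic to a pseudo-Anosov map. Then every interior closed orbit of the
pseudo-Anosov suspension, and every degeneracy curve, is isotopic in the mapping
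torus to a closed orbit of the suspension of $f$.
\end{theorem}

\begin{lemma}\label{lem_pA}
Let $f$ be an orientation-preserving diffeomorphism of a compact connected
oriented surface $\Sigma$, with dense recurrent points, and let $\eps>0$. There
are a diffeomorphism $f'$, obtained from $f$ by an isotopy supported in the
interior with tracks of diameter less than $\eps$, and a finite $f'$-invariant
set $P$ in the interior, such that the class of $f'$ on $\Sigma-P$ is
pseudo-Anosov. One orbit in $P$ may be chosen to follow an arbitrarily long orbit
segment through any given boundary component.
\end{lemma}
\pf
Thicken the handles of a fine handle decomposition, so that $\Sigma$ is covered
by three families of disjoint small discs. Close up finitely many almost closed
interior orbit segments by a small isotopy. This gives a map $f_1$ with a finite
invariant set $P$, which we take to have several points in each region cut out by
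the boundaries of the discs. For the last assertion, start one segment very near
a recurrent point of the boundary.

Pull the discs slightly off $\del\Sigma$, and choose in each finitely many curves
which fill it relative to $P$, including its boundary. Together these fill
$\Sigma-P$. Keep one curve from each $f_1$-orbit of isotopy classes. We claim
that composing $f_1$ with high powers of the Dehn twists in the remaining curves
gives a pseudo-Anosov class. If the twists are performed one family of discs at a
time, no point moves by more than three disc diameters, so the claim proves the
lemma.

The claim is of the type proved by Fathi \cite{Fat}, and can be seen as follows.
Drill the curves out of distinct fibres of the mapping torus. An essential torus
can be isotoped so that these fibres cut it into annuli, each of which is
vertical or turns around a drilled curve. Unless it is peripheral, it shows that
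two of the curves lie in one orbit, or yields a curve disjoint from all the
orbits. Neither is possible. By Thurston's theorems \cite{Thu}, the drilled
manifold and its long Dehn fillings are hyperbolic, so the twisted monodromy is
pseudo-Anosov.
\qed

\section{Spheres in pseudo-Anosov link complements}\label{sec_Spheres}

\subsection{The stable foliation}

Let $K\subset M$ be a link such that $E=M-K$ is the mapping torus of a
pseudo-Anosov map, all of whose singularities are punctures. Let $d_i$ be the
degeneracy curve at the component $K_i$. We assume:
\begin{itemize}
\item[(A)] no $d_i$ is a meridian;
\item[(B)] no class in $H^1(M;\real)$ is positive on all the $d_i$.
\end{itemize}

The universal cover of $E$ is $\mathcal O\times\real$, where $\mathcal O$ is the
universal cover of the fibre. Let $t$ be the second coordinate, so that the
suspension flow is $\del_t$. The flat structure gives a developing map
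$(x,y):\mathcal O\to\real^2$, with $y$ constant on stable lines. After scaling
$t$, each deck transformation acts by
\begin{equation}
 (x,y,t)\mapsto(\pm e^{\tau}x+x_0,\ \pm e^{-\tau}y+y_0,\ t+\tau),
\end{equation}
with the same sign in both places. It preserves $dt$, the form $dx\wedge dy$,
and the metric $e^{-2t}dx^2+e^{2t}dy^2+dt^2$.

By (A), the level surfaces of $y$ extend to a singular foliation of $M$ with at
least one prong along each $K_i$. {\em One-pronged components are allowed.} A
{\sc singular leaf} is the union of some $K_i$ with the half-open annuli attached
to it. The other leaves are planes, annuli and M\"obius bands. Each nonplanar
leaf deformation retracts to a {\sc core}, which is a closed orbit or a component
of $K$. Any compact subset of the leaf lies in a tubular neighborhood of the core
containing no other component of $K$. Each singular leaf meets each transversal
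in a countable dense set. The forward orbit of a point on a nonsingular leaf
accumulates somewhere in $E$.

A loop in a leaf is {\sc essential} if it is not contractible in that leaf.

\begin{theorem}\label{thm_Spheres}
Assume (A) and (B). Suppose we are given either
\begin{enumerate}
\item a homotopically nontrivial embedded sphere transverse to $K$; or
\item when $M=S^3$, the level spheres of a Morse function $\phi$ with two
critical points, whose restriction to $K$ is Morse.
\end{enumerate}
Then one of these spheres, after an isotopy of the pair $(M,K)$, contains an
essential simple closed curve in a leaf.
\end{theorem}

The outline of the proof follows the arguments of Novikov \cite{Nov} and Gabai
\cite{Gab} for spheres in foliated manifolds. The new difficulty is that
one-pronged singularities allow nontrivial recurrence on a sphere.

Triangulate $M$ so that $K$ is a subcomplex, $y$ is affine on each simplex, and
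$x,y,t$ are bounded on each lift of a simplex minus $K$. Away from $K$, one uses
the affine structure of $E$. A polyhedral tube about $K_i$ is the mapping
cylinder of a fibration of its boundary by meridians transverse to the prongs,
and there $y$ extends conically. By density we may put all vertices on singular
leaves. The same can be arranged after any subdivision, by moving the new
vertices slightly.

After an isotopy of $(M,K)$ and a subdivision, $\phi$ is affine on simplices and
nonconstant on the edges of $K$. In case (1), we take the sphere to be a level of
such a function defined near it. Triangulate the level spheres by adding
diagonals, with the same choice for parallel quadrilaterals. An
{\sc admissible sphere} is obtained from a level sphere by sliding those of its
vertices which lie on open edges of $M$ along these edges. This is an isotopy of
$(M,K)$.

A polyhedron containing an essential loop contains a simple one. So {\em we
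assume for the rest of this section that no admissible sphere contains an
essential loop}, and seek a contradiction.

\subsection{Traces}

Let $S$ be admissible. A {\sc trace} is a path component of the intersection of
$S$ with a leaf. It is {\sc ordinary} if it contains no vertex of $S$. A
{\sc one-sided trace} is a path which is continued through vertices by following
the ordinary traces on a chosen side. Ordinary traces are special cases.

A compact connected polyhedron in a trace lifts to the universal cover of its
leaf. As in Reeb's stability theorem, a neighborhood of it therefore lifts to a
{\sc box}. By this we mean a foliated immersion into $M$ of the product of an
interval and a disc with a standard $p$-pronged foliation, where $p=2$ for a
nonsingular leaf. In particular, a closed one-sided trace has trivial holonomy.

The set $S\cap K$ is finite, and a simple closed curve on $S$ bounds a disc.
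Stokes' theorem gives a constant $C$, depending on $S$, such that
\begin{equation}\label{eq_Stokes}
 \Big|\int_c dt\Big|\leq C\qquad\text{for every simple closed curve }c\subset S-K.
\end{equation}

\begin{lemma}\label{lem_Drift}
Along any infinite one-sided half-trace, $\liminf|t|<\infty$.
\end{lemma}
\pf
A one-sided trace which meets vertices infinitely often is periodic. Its
holonomy is trivial, so $t$ is bounded. Hence we may assume that the half-trace
avoids vertices and is not closed. Let $\sigma_0,\sigma_1,\dots$ be its
successive segments in triangles of $S$. The segments in one triangle are ordered
by $y$.

Suppose that some $\sigma_a$ has other segments on one side, but no nearest one.
Then for infinitely many $b$, the segment $\sigma_b$ is nearer to $\sigma_a$ on
that side than all earlier segments. Joining $\sigma_b$ to $\sigma_a$ across the
triangle gives a simple closed curve, and (\ref{eq_Stokes}) proves the lemma.

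Otherwise, for all large $a$, the segment $\sigma_a$ has a nearest neighbor
$\sigma_{n(a)}$ on its right, with no vertex of the triangle at an intermediate
level. The two segments cross the same edge and remain neighbors in the next
triangle. Thus $n(a+1)=n(a)\pm1$ with a constant sign, which must be $+$. It
follows that the sequence of edges crossed is eventually periodic.

The holonomy around one period is an affine map with a bounded infinite forward
orbit, so it is a strict contraction. Its fixed point gives a closed one-sided
trace with nontrivial holonomy, which is impossible.
\qed

The last paragraph shows that a half-trace which avoids vertices and crosses an
eventually periodic sequence of edges is closed.

\begin{lemma}\label{lem_Return}
Let $J$ be a finite union of closed segments in the interiors of edges of $S$ on
which $y$ is nonconstant. With finitely many exceptions, every trace leaving $J$
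returns to $J$. The return arcs form bands of parallel arcs, whose number is
bounded in terms of $S$ and the number of segments.
\end{lemma}
\pf
Cut each side of $J$ at the points whose trace reaches a vertex or an endpoint of
$J$ before returning to the interior of $J$. The number of cuts is bounded. The
traces from one of the resulting open intervals run in parallel, so either all
of them return or none does.

If none does, they form an infinite band whose width is proportional to $e^t$.
By Lemma~\ref{lem_Drift}, it crosses some edge infinitely often in the same
direction with width bounded below. Two of these crossings overlap, so the
sequence of edges is eventually periodic. Then the traces are closed, and they
return after all.
\qed

\subsection{Renormalization}

Call an admissible sphere {\sc special} if all of its vertices, with at most one
exception, lie on singular leaves. The next proof rescales by the pseudo-Anosov
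flow, in the spirit of Masur's criterion \cite{Mas}.

\begin{prop}\label{prop_Closed}
On a special sphere $S$, every ordinary trace is closed.
\end{prop}
\pf
The closed ordinary traces fill finitely many open annuli, whose boundaries pass
through vertices. Let $W$ be the closure of the union of the other ordinary
traces, and suppose that $W\neq\emptyset$. Then $W$ has interior.

If $S$ has an exceptional vertex and it lies in $W$, call it $p$. Otherwise
choose $p$ in the interior of $W$ and of a triangle, on a nonsingular leaf
containing no vertex of $S$, and make it a vertex by coning.

{\bf Step 1: Bands and their areas.}
Lift the star of $p$, minus $K$, so that $t(p)=0$. No vertex of the link lies at
the level $y(p)$. For a short interval $I$ about $y(p)$, let $Z$ be the part of
the star where $y\in I$. It meets the link in $2k>0$ segments, which we call
{\sc gates}. Inside $Z$ the traces join the gates in pairs, by one rule for
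$y>y(p)$ and by another for $y<y(p)$. If $p$ was added by coning, then $k=1$ and
the rules agree.

By Lemma~\ref{lem_Return}, the traces outside $Z$ form a bounded number of
{\sc outer bands} from gate to gate. We count each band once from each end. By
the choice of $p$, every vertex on the side of an outer band lies on a singular
leaf. Let the $j$th band leave $Z$ at the levels $I_j\subset I$, and let its lift
end on $g_jZ$. Closing one of its arcs inside $Z$, we see from (\ref{eq_Stokes})
that the time shift $\tau(g_j)$ is bounded independently of $I$.

When the band crosses a triangle at height $t$, the coordinate $x$ varies by at
most $Ce^t$, and the band occupies a strip of width comparable to $|I_j|e^t$. The
strips in one triangle are disjoint. Hence, independently of $I$,
\begin{equation}\label{eq_Area}
 \sum_j|I_j|\sum_{\text{crossings of band }j}e^t\ \leq\ C .
\end{equation}

Let $U\subset\mathcal O$ be the unstable segment through $p$ with levels $I$. The
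stable segments from $U$ to $g_jU$ at the levels $I_j$ fill a rectangle, possibly
degenerate. Let $\ell_j$ be its signed length in $x$. We call a band with
$\ell_j\neq0$ positive or negative, according as the orientation which its
rectangle inherits from $S$ agrees with $dx\wedge dy$ or not. Along a lifted
trace, two bands have the same sign exactly when their $x$-displacements have the
same direction. Put
\[
 A(I)=\sum_j|I_j|\,|\ell_j| .
\]
This is bounded, by (\ref{eq_Area}). The outer bands for $I'\subset I$ are
concatenations of disjoint sub-bands of those for $I$, and displacements add.
Therefore $A(I')\leq A(I)$.

{\bf Step 2: The rescaled bands stabilize.}
The forward orbit of $p$ accumulates in $E$. So there are deck transformations
$k_n$ with $\tau(k_n)\to-\infty$ and $k_np\to q$ in $\mathcal O$. Fix a short
unstable segment $U_\infty$ centred at $q$, with levels $I_\infty$. The intervals
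$I^n=k_n^{-1}I_\infty$ shrink to $y(p)$, and we may take them nested. Apply $k_n$
to the system of bands for $I^n$. This preserves areas and time shifts, and
$k_nU\to U_\infty$. Passing to a subsequence, we may assume that the number of
bands and their gates are constant, and that their intervals converge in
$I_\infty$.

Consider a band whose width does not tend to zero. By (\ref{eq_Area}), $x$ is
bounded on it. There are only finitely many homotopy classes of stable segments
of bounded length from $U_\infty$, followed by flow segments of bounded duration,
which return to $U_\infty$. So we may take its deck transformation to be
constant.

Each side of this band passes through an end of a gate or through a vertex. In
the first case, its level is determined by $I_\infty$ and the deck
transformation. In the second, the vertex lies on a singular leaf at a fixed
distance from $K$. By (\ref{eq_Area}) again, the stable line at that level then
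reaches a puncture within a bounded distance of $U_\infty$. Only finitely many
levels have this property. So we may take the interval of the band to be constant
as well.

The remaining bands now have constant total width, which tends to zero. Hence
there are none. Thus {\em the rescaled intervals $I_j$ and transformations $g_j$
are independent of $n$}. Only the switching level $y(k_np)\to y(q)$ and the
reference segment $k_nU$ vary. From now on the $\ell_j$, and the signs of the
bands, refer to $U_\infty$.

The $\ell_j$ are not all zero. Otherwise every $g_j$ would preserve the unstable
line through $q$, and $\tau$ is injective on the stabilizer of this line. The
successive visits of a nonclosed trace to $Z$ would be described by elements of
this stabilizer, each occurring at most $2k$ times. As $\tau$ takes discrete
values, we would have $|t|\to\infty$, contrary to Lemma~\ref{lem_Drift}. We orient
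$S$ so that there is a positive band.

{\bf Step 3: The signs separate.}
If $p$ is the exceptional vertex, fix a large $n$ and slide $p$ along its edge to
the level $k_n^{-1}y(q)$. This gives an admissible sphere $S'$ with the same
outer bands and with rescaled switching level exactly $y(q)$. Otherwise put
$S'=S$. We claim that no ordinary trace of $S'$ passes through both a positive
and a negative band.

Suppose one does. Then there is a thin strip of parallel arcs which begins with a
positive band and ends with a negative one. By narrowing it, we may assume that
its passages through $Z$ stay a definite distance from the level $y(q)$. For all
large $n$ the same strip occurs among the rescaled bands of $S$ for $I^n$. Its
first and last displacements are opposite and bounded away from zero.

For $m\gg n$, the interval $I^m$ misses the levels of these passages. An outer
band for $I^m$ thus uses an arc of the strip either entirely or not at all. The
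cancellation along the strip gives $A(I^m)\leq A(I^n)-\kappa$, with $\kappa>0$
independent of $n$. This is impossible, since $A\geq0$.

{\bf Step 4: A positive class.}
Let $F\subset S'$ be the closure of the union of the ordinary traces which pass
through a positive band. Apply Lemma~\ref{lem_Return} to the ends of the positive
bands. It shows that $F$ is a finite union of bands, and that a one-sided trace in
$F$ passes through positive bands at bounded intervals. By Step 3, all
$x$-displacements along such a trace have the same direction. A positive band at
height $t$ contributes at least a constant times $e^t$. So by
Lemma~\ref{lem_Drift}, {\em $x$ runs from $-\infty$ to $+\infty$ along every
one-sided trace in $F$}.

The boundary of $F$ is a sum of loops in traces. These bound in their leaves, so
$F$ can be completed to a 2-cycle $\hat F$ in $M$ by chains in finitely many
leaves. We compute its intersection numbers with curves in $E$. For this purpose
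we may homotope it in $M/K$, moving points within leaves, and replace each band by
its horizontal rectangle followed by a piece tangent to the flow. A generic flow
segment then meets $\hat F$ only in the rectangles, and always positively.

Fix $i$. A stable prong of $K_i$ is dense, so it crosses the interior of a
positive rectangle. Follow a one-sided trace from there in the direction of the
puncture. Since $x$ is unbounded in that direction, some rectangle has the
puncture on its side and covers the germ of a quadrant there.

Take a generic flow segment which stays in this quadrant near $K_i$ for $n$
periods of $d_i$. It meets that rectangle at least $n-O(1)$ times. Close it up by
an arc of bounded length, contributing $O(1)$ intersections, to a loop in the
class $n[d_i]+O(1)$. Letting $n\to\infty$ gives $\hat F\cdot d_i>0$. This holds
for all $i$, contradicting (B).
\qed

\subsection{Proof of Theorem~\ref{thm_Spheres}}

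Let $S$ be special. By Proposition~\ref{prop_Closed}, it consists of finitely
many annuli of closed traces and finitely many compact traces through vertices.
Each trace has a neighborhood which lifts to a box.

In case (1), cut $S$ along closed ordinary traces into pieces which lift to
boxes. Cap each piece with leaf discs in its box. The capped pieces are
null-homotopic, and the two caps on any circle are homotopic because leaves are
aspherical. So $S$ is null-homotopic, a contradiction.

In case (2), fix a planar leaf $\Lambda$. Each trace has a compact neighborhood in
its box whose frontier meets $S$ only off the central leaf. By compactness, $S$
has a polyhedral neighborhood $\mathcal N$ such that every component of
$\Lambda\cap\mathcal N$ lies in the image of a single leaf of one of finitely many
boxes. These components thus lie in discs of $\Lambda$ of uniformly bounded
diameter. Hence $\Lambda-\mathcal N$ has exactly one unbounded component, and so
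does $\Lambda-S$. Label $S$ {\sc upper} or {\sc lower} according to the side of
$S$ which contains it. All special spheres sufficiently close to $S$ lie in
$\mathcal N$, and have the same label as $S$.

Between two consecutive vertex levels of $\phi$, the admissible spheres are
parametrized by an open cube. The special ones form a path-connected subset, as
one may move one vertex at a time between points of singular leaves. So they all
have the same label. A special sphere at a vertex level is a limit of special
spheres from the cubes on either side. Thus the label is the same for all levels.
But it is upper near the minimum of $\phi$ and lower near the maximum. This
contradiction completes the proof.
\qed

\section{Proof of Theorems \ref{thm_Main} and \ref{thm_Pair}}\label{sec_Proof}

\begin{prop}\label{prop_Weak}
Let $X$ be weakly stable on $M$, and assume one of the following.
\begin{itemize}
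\item[I.] $Y=M=S^3$.
\item[II.] $Y=M$ is reducible, and $X$ has a null-homologous invariant
probability measure.
\item[III.] $M=S^3$, and $Y$ is the exterior of an unknotted closed orbit
$\gamma$ with positive rotation number. Some invariant probability measure on
$M-\gamma$ has nonpositive mean linking with $\gamma$.
\end{itemize}
Then $X$ has a closed orbit in the interior of $Y$ which is a rational unknot
in $Y$.
\end{prop}
\pf
Call a knot {\sc good} if it satisfies the hypothesis of Lemma~\ref{lem_Sat}. In
case III we add an outer collar to $Y$, so that this makes sense for knots on
$\del Y$. If good knots converge uniformly to a positive multiple of a knot $o$,
then $o$ is good.

Apply Proposition~\ref{prop_Approx}, with (4) in case II and (5) in case III. We
shall find a good closed orbit of $X_\delta$ whose period is bounded independently
of $\delta$.

{\em The spheres.}
In case I, choose a Morse function $\phi$ with two critical points such that
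$X\phi,\dots,X^4\phi$ have no common zero. This is a generic condition. By Rolle's
theorem and Proposition~\ref{prop_Approx}(1), each level meets $L^1\cup L^2$ in at
most $CN$ points. The bound survives small perturbations of $\phi$.

In case II, take a family of parallel homotopically nontrivial spheres. In case
III, take a fibration of $Y$ by meridian discs. The length of $L^1\cup L^2$ in $Y$
is at most $CN$. By the coarea formula, some member of the family meets it
transversally in at most $C'N$ points.

Put $M'=M$ in cases I and II. In case III, let $M'=S^1\times S^2$ be the filling
of $Y$ in which the chosen disc closes up to a sphere.

{\em The model.}
Blow up $L^1$ and $L^2$, and also $L^0$ and $\gamma$ when they are present. The
form $\eta^1$ fibres the resulting manifold over the circle, transversally to
$X_\delta$. The return map $f$ of a connected fibre has dense recurrent points,
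since $X_\delta$ preserves volume. Apply Lemma~\ref{lem_pA}, and let $X'$ be the
corresponding perturbation of $X_\delta$ near this fibre. In case III, include in
$P$ an orbit which follows $\del Y$ long enough to link $\gamma$ positively.

Let $K\subset M'$ consist of the links $L^i$, the orbits through $P$, the interior
singular orbits of the pseudo-Anosov model and, in case III, the core of the
filling. The form $\eta^1$ extends over $L^0$ and the orbits through $P$, and is
positive on them. So their degeneracy curves are positive multiples of them in
homology. Condition (B) follows: it is trivial in case I, it comes from $L^0$ in
case II, and it comes from $L^0$ and the chosen orbit of $P$ in case III.

{\em The unknot.}
If (A) fails, Theorem~\ref{thm_Persist} gives a closed orbit of $X'$ isotopic to a
meridian of $K$. It bounds a disc in $Y$, and its $\eta^1$-period is bounded by
Proposition~\ref{prop_Approx}(2) and our intersection bounds.

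Otherwise, put the spheres in general position with $K$.
Theorem~\ref{thm_Spheres} gives a curve $c$ on one of them, with nonzero winding
number about the core $o$ of a leaf. In case III, $o$ is not the core of the
filling, because $c$ is contractible in $M'$. The sphere meets that core only
once, so $c$ bounds a disc in $Y$. Thus $o$ is good in all cases.

Let $i=2$ if $o\subset L^1$, and $i=1$ otherwise. Then $c$ is homologous to a
nonzero multiple of $o$ off $L^i$. Stokes' theorem on the disc bounded by $c$ gives
\begin{equation}\label{eq_Period}
 \int_o\eta^i\ \leq\ \Big|\int_c\eta^i\Big|\ \leq\ C'',
\end{equation}
with $C''$ independent of $\delta$ and $\eps$. If $o$ belongs to one of the links
$L^0,L^1,L^2$, it is a good orbit of $X_\delta$ of period at most $C''/a$. If not,
then $o$ is an orbit of $X'$, or is isotopic to one by Theorem~\ref{thm_Persist}.

{\em The limits.}
Fix $\delta$ and let $\eps\to0$. The good orbits of $X'$ just found cross the
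fibre a bounded number of times. A subsequence converges to a multiple of a closed
orbit of $X_\delta$, with the same $\eta^1$-period. Blowing down to $Y$, we get in
every case a good closed orbit of $X_\delta$ of bounded period.

Now let $\delta\to0$. The periods are also bounded below, since $X$ is
nonsingular. So a subsequence converges to a multiple of a good closed orbit of
$X$. In case III this orbit is null-homologous in $Y$. It cannot lie on $\del Y$,
where the rotation number is nonzero. Lemma~\ref{lem_Sat} finishes the proof.
\qed

\medskip\noindent{\em Proof of Theorem~\ref{thm_Main}:}
If $u$ has a cross-section, then $M$ fibres over the circle, and our hypothesis
forces $M=S^1\times S^2$. Otherwise, some convex combination of finitely many
ergodic measures is null-homologous. Each of them lives on a level set of $B$.
Choose the layers of Proposition~\ref{prop_Stab} to avoid these levels.

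Suppose that no closed orbit of $u$ is a rational unknot. If the direction of $u$
is constant on a layer, it is not a compressing slope, since the orbits would
then bound discs. By Lemma~\ref{lem_Slope}, we can make the direction nonconstant
by a small change which creates no rational unknots. The resulting field is weakly
stable, has a null-homologous invariant measure, and has no rationally unknotted
orbit. This contradicts case I or II of Proposition~\ref{prop_Weak}.
\qed

\medskip\noindent{\em Proof of Theorem~\ref{thm_Pair}:}
Orient $S^3$ so that the rotation number is positive, and let $V$ be the exterior
of $\gamma$. Every invariant probability measure on $\del V$ has positive mean
linking with $\gamma$.

Suppose the same is true of all invariant probability measures on $V$. Then
Schwartzman's theorem gives a cross-section which is a meridian disc. The return
map preserves a finite area on the open disc, so it has an interior fixed point by
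Brouwer's translation theorem. The corresponding orbit is a core of $V$, and (1)
holds.

Otherwise, some ergodic measure on the interior of $V$ has nonpositive mean
linking. Choose the layers to avoid its level and the level of $\gamma$. Repeat the
preceding proof, using Lemma~\ref{lem_Slope} in $V$ and case III. We obtain a
closed orbit of $u$ which is a rational unknot in $V$, and so bounds a disc there.
This gives (2).

The alternatives exclude each other, since in (1) every other closed orbit links
$\gamma$.
\qed

\section{Short unknots in Beltrami flows}\label{sec_Short}

For a Beltrami field no layers are needed, and the constant in (\ref{eq_Period})
can be identified with a flux of vorticity.

\begin{theorem}
Let $u$ be a Beltrami field on $S^3$, and let $S_s$ be the level spheres of a
Morse function $\phi$ with two critical points. Then $u$ has an unknotted closed
flowline $\gamma$ with
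\[
 \int_\gamma\alpha\ \leq\ \frac12\max_s\int_{S_s}|d\alpha| .
\]
The constant $\frac12$ is optimal.
\end{theorem}
\pf
Let $w$ be the maximum on the right. It depends continuously on $\phi$, and by
Lemma~\ref{lem_Sat} a limit of unknotted orbits of bounded period is unknotted. So
we may take $\phi$ generic as in case I. The field $X=u/\alpha(u)$ preserves
$\alpha(u)\mu$ and is weakly stable with $\beta=\alpha$. Periods of $X$ are
circulations of $u$, and in Proposition~\ref{prop_Approx} we may take any $a<1$.

The curve $c$ in (\ref{eq_Period}) bounds two discs on its sphere. Using the one
with fewer punctures, we can replace $C''$ by
\[
 \frac1{2N}\max_s\#(L^i\cap S_s).
\]
(When (A) fails, the bound is $1/N$.) We claim that the upper limit of this
quantity as $\delta\to0$ is at most $w/2$.

Choose $D$ so that it meets each level of $\phi$ in a set of area zero, and
consider levels $s_\delta\to s$. By Sard's theorem, almost every step is
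transverse to $S_s$ and has its ends off $S_s$. Nearby arcs meet $S_{s_\delta}$
the same number of times as such a step meets $S_s$, and every arc of $L^i$ meets
it a bounded number of times. The arcs of $L^i$, weighted by $1/N$, become
distributed according to the flux $|d\alpha|$ on $D$. Hence
$\#(L^i\cap S_{s_\delta})/N\to\int_{S_s}|d\alpha|$, which proves the claim.

We obtain an unknotted orbit of period at most $w/(2a)$, and let $a\to1$.

For the unit Hopf field on the round sphere, every flowline has circulation
$2\pi$. If $\phi$ is a linear coordinate, then
$\int_{S_s}|d\alpha|=4\pi(1-s^2)$, so equality holds.
\qed

\begin{thebibliography}{CDHR}

\bibitem[AK]{AK} V. Arnold and B. Khesin, {\em Topological Methods in
Hydrodynamics}, Springer, 1998.

\bibitem[AF]{AF} D. Asimov and J. Franks, Unremovable closed orbits, in
{\em Geometric Dynamics}, Lecture Notes in Math. 1007, Springer, 1983.

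\bibitem[Boy]{Boy} P. Boyland, Isotopy stability of dynamics on surfaces,
{\em Contemp. Math.} 246 (1999); arXiv:math/9904160.

\bibitem[CV1]{CV1} K. Cieliebak and E. Volkov, First steps in stable Hamiltonian
topology, {\em J. Eur. Math. Soc.} 17 (2015); arXiv:1003.5084.

\bibitem[CV2]{CV2} K. Cieliebak and E. Volkov, A note on the stationary Euler
equations of hydrodynamics, {\em Ergodic Theory Dynam. Systems} 37 (2017);
arXiv:1402.6484.

\bibitem[CW]{CW} A. Cioba and C. Wendl, Unknotted Reeb orbits and nicely embedded
holomorphic curves, {\em J. Symplectic Geom.} 18 (2020); arXiv:1609.01660.

\bibitem[CDHR]{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz and A. Rechtman,
Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy,
arXiv:2202.01506.

\bibitem[EG]{EG} J. Etnyre and R. Ghrist, Stratified integrals and unknots in
inviscid flows, {\em Contemp. Math.} 246 (1999); arXiv:math/9905009.

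\bibitem[Fat]{Fat} A. Fathi, Dehn twists and pseudo-Anosov diffeomorphisms,
{\em Invent. Math.} 87 (1987).

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, {\em Travaux de
Thurston sur les surfaces}, Ast\'erisque 66--67, 1979.

\bibitem[Fri]{Fri} D. Fried, The geometry of cross sections to flows,
{\em Topology} 21 (1982).

\bibitem[Gab]{Gab} D. Gabai, Foliations and the topology of 3-manifolds III,
{\em J. Differential Geom.} 26 (1987).

\bibitem[Hal]{Hal} T. Hall, Unremovable periodic orbits of homeomorphisms,
{\em Math. Proc. Cambridge Philos. Soc.} 110 (1991).

\bibitem[Hof]{Hof} H. Hofer, Pseudoholomorphic curves in symplectizations with
applications to the Weinstein conjecture in dimension three, {\em Invent. Math.}
114 (1993).

\bibitem[HWZ]{HWZ} H. Hofer, K. Wysocki and E. Zehnder, Unknotted periodic orbits
for Reeb flows on the three-sphere, {\em Topol. Methods Nonlinear Anal.} 7 (1996).

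\bibitem[HS]{HS} U. Hryniewicz and P. Salom\~ao, On the existence of disk-like
global sections for Reeb flows on the tight 3-sphere, {\em Duke Math. J.} 160
(2011); arXiv:1006.0049.

\bibitem[HT]{HT} M. Hutchings and C. Taubes, The Weinstein conjecture for stable
Hamiltonian structures, {\em Geom. Topol.} 13 (2009).

\bibitem[Mas]{Mas} H. Masur, Hausdorff dimension of the set of nonergodic
foliations of a quadratic differential, {\em Duke Math. J.} 66 (1992).

\bibitem[Nov]{Nov} S. Novikov, Topology of foliations, {\em Trans. Moscow Math.
Soc.} 14 (1965).

\bibitem[Rec]{Rec} A. Rechtman, Existence of periodic orbits for geodesible
vector fields on closed 3-manifolds, {\em Ergodic Theory Dynam. Systems} 30
(2010).

\bibitem[Sch]{Sch} S. Schwartzman, Asymptotic cycles, {\em Ann. of Math.} 66
(1957).

\bibitem[Thu]{Thu} W. Thurston, Three-dimensional manifolds, Kleinian groups and
hyperbolic geometry, {\em Bull. Amer. Math. Soc.} 6 (1982).

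\bibitem[WE]{WE} {\em The Weinstein conjecture for Euler fields in dimension
three}, preprint, arXiv:2612.37265.

\bibitem[Zun]{Zun} J. Zung, Pseudo-Anosov representatives of stable Hamiltonian
structures, arXiv:2410.02186.

\end{thebibliography}

\end{document}
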